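\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{fullpage}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Hq}{\mathbb{H}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\A}{\mathscr{A}}
\newcommand{\X}{\mathscr{X}}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\Imm}{\mathrm{Imm}}
\newcommand{\vp}{\vec{\Phi}}
\newcommand{\n}{\vec{n}}
\newcommand{\db}{\bar{\partial}}
\newcommand{\eps}{\varepsilon}
\newcommand{\s}[2]{\langle #1,#2\rangle}
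\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}
\begin{document}

\title{Widths of Min-Max Willmore Spheres and the $16\pi$ Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Kusner's $16\pi$ conjecture: the sphere can be everted through immersions of Willmore energy at most $16\pi$, this value being reached only once, at the Morin surface. More generally, we determine the width of every non-trivial Willmore mountain-pass problem between two immersed spheres in $\R^3$. We also show that the width of a closed $d$-parameter family is at most $4\pi(2d+1)$, a bound which is sharp for based loops.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper computes the widths of min-max problems for the Willmore energy of spheres in $\R^3$, including the cost of the sphere eversion. The viscosity method of Rivi\`ere \cite{R} and the index estimates of Michelat \cite{M} express such a width through branched Willmore spheres, but they do not give its value. We obtain the value by another route: an immersion is replaced by the potential of its Dirac operator, and competitors are built by deforming this potential.

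Let $\Imm=\Imm(S^2,\R^3)$ be the space of smooth immersions. The Willmore energy of $\vp\in\Imm$ is
\[
W(\vp)=\int_{S^2}|\vec H|^2\,d\mathrm{vol}_g,
\]
where $g$ is the induced metric and $\vec H$ is half the trace of the second fundamental form. We write $\iota_+$ for the standard embedding and $\iota_-=-\iota_+$. The \emph{width} of a family $\A$ of maps from a compact space to $\Imm$ is
\[
\beta(\A)=\inf_{A\in\A}\max\,W\circ A .
\]
By smoothing, it is unchanged if one allows $W^{3,2}$ immersions as in \cite{M}.

Our starting point is Theorem 1.1 of \cite{M}, which builds on \cite{R,MR}. For a non-trivial $d$-dimensional admissible family of spheres in $\R^n$, it realises the width by finitely many branched Willmore spheres whose Morse indices add up to at most $d$. For $n=3,4$ it also gives $\beta(\A)\in4\pi\N$. Later work classified branched Willmore spheres \cite{Mar}, computed the index of the immersed ones \cite{HM,HKM}, and studied the index under bubbling \cite{M2}. On the global side, Kuwert and Sch\"atzle \cite{KS} described the sub-level sets of $W$ up to $8\pi$. M\"ader-Baumdicker and Seidel \cite{MS} extended this to $12\pi$, and asked what happens between $12\pi$ and $16\pi$. For $n=3$, we sharpen the theorem of \cite{M} as follows.

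\begin{theorem}\label{main}
\begin{enumerate}
\item[(1)] Let $\A$ be a homotopy class of maps from a finite $d$-dimensional CW complex to $\Imm$. Then $\beta(\A)\leq4\pi(2d+1)$.
\item[(2)] Let $\A$ be the family of all paths joining two immersions $\vp_0,\vp_1$, and let $\widehat\beta=\max\{W(\vp_0),W(\vp_1)\}$. Then
\begin{equation}\label{formula}
\beta(\A)\leq\max\Big\{16\pi,\ 4\pi\Big\lfloor\frac{\widehat\beta}{4\pi}\Big\rfloor+4\pi\Big\},
\end{equation}
with equality whenever $\A$ is non-trivial, that is, whenever $\beta(\A)>\widehat\beta$.
\item[(3)] The set $\{W<\omega\}\subset\Imm$ has exactly $2$, $4$ and $6$ path components for $\omega$ in $(4\pi,8\pi]$, $(8\pi,12\pi]$ and $(12\pi,16\pi]$ respectively. For $\omega>16\pi$ it has at most $3$.
\end{enumerate}
\end{theorem}

The main example is the sphere eversion. Every path from $\iota_+$ to $\iota_-$ has a quadruple point \cite{MB}, so its maximal energy is at least $16\pi$ \cite{LY}. Kusner conjectured in the 1980s that some eversion satisfies $W\leq16\pi$ throughout; see \cite[Section 1.6]{MS} and \cite[Open Problem 4]{R}. He found a Willmore sphere $\vp_M$ of energy $16\pi$, the Morin surface, to serve as half-way model \cite{K}. The conjecture is supported by the numerical work \cite{F+}, and $\vp_M$ is known to have Morse index one \cite{HM}.

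\begin{theorem}\label{main2}
Every homotopy class of paths from $\iota_+$ to $\iota_-$ in $\Imm$ contains a path $\{\vp_t\}_{t\in[0,1]}$ such that
\[
\vp_{1/2}=\vp_M\qquad\text{and}\qquad W(\vp_t)<16\pi\quad\text{for all }t\neq\tfrac12 .
\]
In particular the cost of the sphere eversion is $16\pi$. It is attained, and it is realised by a single smooth Willmore sphere of Morse index one.
\end{theorem}

We next turn to the question, raised in \cite{M}, of the widths of homotopy classes. For $d\geq1$ and $\Gamma\in\pi_d(\Imm,\iota_+)$, let $\beta_\Gamma$ be the width of the family of based representatives of $\Gamma$. We say that $\Gamma$ is \emph{rotational} if it is represented in the orbit $SO(3)\cdot\iota_+$. In that case $\beta_\Gamma=4\pi$.

\begin{theorem}\label{main3}
If $\Gamma\in\pi_d(\Imm,\iota_+)$ is not rotational, then $12\pi\leq\beta_\Gamma\leq4\pi(2d+1)$. In particular $\beta_\Gamma=12\pi$ for every non-rotational $\Gamma\in\pi_1(\Imm,\iota_+)=\Z_2\times\Z$.
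\end{theorem}

Thus, contrary to a remark in the introduction of \cite{M}, the cost of the eversion is not the width of a generator of $\pi_1(\Imm)$.

Here is the idea of the proofs. A conformal immersion is given by a solution of a Dirac equation $D\psi=u\psi$, and its energy is $4\int u^2$. The position of $0$ in the spectrum of $D-u$ is an integer, which we call the \emph{level} of the immersion. Since eigenvalues are monotone in $u$, the negative part of $u$ can be removed without changing the level and essentially without increasing the energy. The surface is then mean-convex, and an inversion near its highest point splits off a round sphere. By induction, all immersions of a given level can be joined at no cost. Changing the level requires a double kernel, which costs at least $16\pi$. The Morin surface has a double kernel because of its symmetry.

\begin{rem}
The quantisation $\beta(\A)\in4\pi\N$ of \cite{M} is used only for the equality in \eqref{formula} when $\widehat\beta\geq16\pi$. We leave several questions open. Our eversion is not produced by the Willmore flow, and we do not show that the flow starting near $\vp_M$ converges. We do not determine $\beta_\Gamma$ for $d\geq2$, nor the exact number of components above $16\pi$. The lower bound in Theorem \ref{main3} is proved only for based families, and we do not treat higher codimension.
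\end{rem}

\section{The Dirac operator of an immersion and its spectrum}

\subsection{A brief introduction to the spinor representation}

We refer to \cite{KuS,KPP,T2} for the facts recalled here. The use of the potential as a coordinate for deforming surfaces appears in \cite{CPS}.

Identify $S^2$ with $\C\cup\{\infty\}$ so that $\iota_+$ is conformal and its oriented normal $\n$ points outwards. We write $\partial=\partial_z$ and $\db=\partial_{\bar z}$. Integrals are taken over $\C$ with respect to $dx\,dy$.

A \emph{spinor} is a pair $\psi=(\psi_1,\psi_2)$ of complex functions which transform as coefficients of $\sqrt{dz}$. A \emph{potential} is a real function $u$ which transforms as the coefficient of $|dz|$. We set
\[
b=\frac1{1+|z|^2},\qquad W(u)=4\int u^2,\qquad\text{so that } W(b)=4\pi .
\]
A potential $u$ is smooth, or positive, if $u/b$ is so on the whole of $S^2$.

Let $\s{\cdot}{\cdot}$ be the real scalar product of $\C^2$. The Dirac operator $D\psi=(\partial\bar\psi_2,-\partial\bar\psi_1)$ is real-linear and symmetric, and $D^2=-\frac14\Delta$. It anticommutes with multiplication by $i$, and it commutes with the quaternions $\Hq=\R\cdot SU(2)$ acting as matrices. \emph{Dimensions and multiplicities of spaces of spinors are counted over $\Hq$.} We denote by $N(u)$ the dimension of the space of solutions on $S^2$ of
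\begin{equation}\label{dirac}
D\psi=u\psi,\qquad\text{that is,}\qquad\db\psi_1=-u\bar\psi_2,\quad\db\psi_2=u\bar\psi_1 .
\end{equation}
The spectrum of the round sphere gives $N(tb)=|t|$ for $t\in\Z$, and $N(tb)=0$ otherwise.

A non-zero solution of \eqref{dirac} determines, up to translation, a conformal map $\vp$ to $\R^3$ by
\[
\partial\vp=\tfrac12\big(\psi_1^2-\psi_2^2,\ i(\psi_1^2+\psi_2^2),\ 2\psi_1\psi_2\big).
\]
With $\rho=|\psi|^2$, its metric is $\rho^2|dz|^2$ and $\vec H=-H\n$, where $H\rho=2u$. Hence $W(\vp)=W(u)$. The zeros of $\psi$ are isolated, and they are branch points of multiplicity at least $3$. Every conformal immersion comes from a unique $u$ and from a nowhere vanishing $\psi$, which is unique up to sign. Multiplying $\psi$ by a quaternion rotates and dilates $\vp$. The potential of $\iota_+$ is $b$.

Every immersion is uniquely the composition of a conformal immersion with a positive diffeomorphism fixing $0,1,\infty$. Both factors depend continuously on the immersion, and these diffeomorphisms form a contractible group \cite{AB,EE}. So every immersion has a potential, and $\Imm$ retracts onto the conformal immersions through a deformation which preserves $W$.

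We use two known inequalities for smooth potentials. The first is the Li--Yau inequality at a branch point \cite{LY,KL}:
\begin{equation}\label{liyau}
W(u)\geq12\pi\quad\text{if a non-zero solution of \eqref{dirac} on $S^2$ has a zero.}
\end{equation}
The second was conjectured by Taimanov \cite{T1}. It is the case of genus $0$ and degree $-1$ of the quaternionic Pl\"ucker estimate of Ferus, Leschke, Pedit and Pinkall \cite{FLPP}:
\begin{equation}\label{plucker}
W(u)\geq4\pi N(u)^2 .
\end{equation}

Finally, let $I_p(y)=-(y-p)/|y-p|^2$. The following lemma is known; we include the argument.

\begin{lemma}\label{inversion}
Let $\vp$ be a conformal immersion of $S^2$ with potential $u$, and let $p\notin\vp(S^2)$. The potential of $I_p\circ\vp$ is
\begin{equation}\label{up}
u_p=u-\rho\,\frac{\s{\vp-p}{\n}}{|\vp-p|^2},
\end{equation}
and $W(u_p)=W(u)$, $N(u_p)=N(u)$.
\end{lemma}

\begin{proof}
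Formula \eqref{up} is the transformation law of the mean curvature, and $W$ is conformally invariant. Identify $\R^3$ with $\Im\Hq$ so that $\partial\vp$ is a nilpotent matrix with image $\C\psi$. Then $I_p(y)=(y-p)^{-1}$. Every spinor can be written $h\psi$ with $h:S^2\to\Hq$. It solves \eqref{dirac} if and only if $(\db h)\psi=0$, that is, if and only if $dh\wedge d\vp=0$ (see \cite{KPP}).

So $N(u)-1$ is the dimension of the space of closed $\Hq$-valued $1$-forms $\alpha$ with $\alpha\wedge d\vp=0$. Since $d(y^{-1})=-y^{-1}dy\,y^{-1}$, the map $\alpha\mapsto\alpha\,(\vp-p)$ is an isomorphism from this space onto the corresponding space for $I_p\circ\vp$.
\end{proof}

\subsection{The level of an immersion}

We need to number the eigenvalues of an operator which is unbounded in both directions, and to allow $L^2$ potentials. Let $\HH=\dot W^{1/2,2}(\C,\C^2)\subset L^4$, with norm $\||D|^{1/2}\psi\|_{L^2}$. The form $\int\s{D\psi}{\psi}$ is represented on $\HH$ by the orthogonal involution $J=D/|D|$.

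For $u\in L^2(\C)$, the form $\int u|\psi|^2$ is represented by a self-adjoint operator $K_u$ with $\|K_u\|\leq C\|u\|_{L^2}$. It is compact, by Rellich's theorem and the density of $C_c^\infty$. The kernel of $J-K_u$ consists of the $L^4$ solutions of \eqref{dirac}. The $L^4$ norm is conformally invariant and points are removable for $L^4$ solutions. So, for regular $u$, this kernel is the space of solutions on $S^2$.

Let $K$ be a self-adjoint $\Hq$-linear operator of finite rank. Choose a $J$-invariant subspace $E$ containing its range, on which $J$ has the eigenvalues $\pm1$ with the same finite multiplicity $n$. List the eigenvalues of $(J-K)|_E$ as $\mu_{1-n}\leq\dots\leq\mu_n$. Truncate them to $[-1,1]$, and extend the list by $-1$ on the left and by $1$ on the right. The resulting sequence $(\lambda_k)_{k\in\Z}$ does not change when $E$ is enlarged.

By Weyl's inequalities, each $\lambda_k$ is a non-increasing $1$-Lipschitz function of $K$. It therefore extends to compact $K$. The values lying in $(-1,1)$ are the eigenvalues of $J-K$ in this interval, with their multiplicities. We write $\lambda_k(u)$ when $K=K_u$. Thus $\lambda_k$ is continuous on $L^2$, and $N(u)$ is the number of $k$ such that $\lambda_k(u)=0$.

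\begin{lemma}\label{basic}
\begin{enumerate}
\item[(a)] If $u\leq v$, then $\lambda_k(u)\geq\lambda_k(v)$. If $v$ is positive, $t\mapsto\lambda_k(u+tv)$ is strictly decreasing as long as it lies in $(-1,1)$.
\item[(b)] $\lambda_k(0)=1$ for $k\geq1$ and $\lambda_k(0)=-1$ for $k\leq0$. Moreover $\lambda_0(b)<0=\lambda_1(b)<\lambda_2(b)$.
\item[(c)] $\lambda_k(-u)=-\lambda_{1-k}(u)$.
\item[(d)] The signs of the $\lambda_k$ are constant along any path on which $N$ is constant. For smooth $u$, they are unchanged by pull-back under a conformal or anti-conformal diffeomorphism of $S^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), the analytic eigenvalue branches have derivative $-\int v|\psi|^2<0$. Part (b) follows from (a) and the values of $N(tb)$. For (c), multiplication by $i$ conjugates $J-K_{-u}$ to $-(J-K_u)$.

The first assertion of (d) follows from continuity. It implies the invariance under the M\"obius group, which is connected and preserves $N$. Finally, the isometry $\psi(z)\mapsto\overline{\psi(\bar z)}$ commutes with $J$ and replaces $u(z)$ by $u(\bar z)$.
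\end{proof}

\begin{defi}
An integer $k$ is a \emph{level} of an immersion with potential $u$ if $\lambda_k(u)=0$.
\end{defi}

The levels of an immersion are $N(u)\geq1$ consecutive integers. By \eqref{plucker}, the level is unique and locally constant on $\{W<16\pi\}$. The level of $\iota_+$ is $1$ and that of $\iota_-$ is $0$. Precomposition with an orientation-reversing diffeomorphism changes the sign of $H$, so it replaces a level $k$ by $1-k$.

\subsection{Concentrating potentials}

Suppose that $J-K$ is an orthogonal sum of two operators of the same kind, with sequences $\lambda'_i$ and $\lambda''_j$. Counting the eigenvalues below a given number gives
\begin{equation}\label{merge}
\lambda_k=\inf_{i+j=k}\max\{\lambda'_i,\lambda''_j\}.
\end{equation}
For $r>0$, we write $v_r(z)=r^{-1}v(z/r)$.

\begin{lemma}\label{decouple}
As $r\to0$, uniformly for $u$ and $v$ in compact subsets of $L^2$,
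\[
W(u+v_r)\to W(u)+W(v),\qquad\lambda_k(u+v_r)\to\inf_{i+j=k}\max\{\lambda_i(u),\lambda_j(v)\}.
\]
\end{lemma}

\begin{proof}
The first limit holds because $v_r\rightharpoonup0$. The dilations $T_r\psi=r^{-1/2}\psi(\cdot/r)$ are isometries of $\HH$. They commute with $J$, they tend weakly to $0$, and $K_{v_r}=T_rK_vT_r^{-1}$.

Up to an arbitrarily small error in norm, we may replace $K_u$ and $K_v$ by their compressions to a fixed subspace $E$ as above. Project $T_r|_E$ onto $E^\perp$ and take the polar part. This gives an isometry $T_r':E\to E^\perp$ which commutes with $J$ and $\Hq$, and $\|T'_r-T_r|_E\|\to0$. Once $T_r$ is replaced by $T'_r$, the two perturbations act on orthogonal subspaces, and \eqref{merge} applies.
\end{proof}

\subsection{Positive potentials}

\begin{lemma}\label{positive}
Let $k\geq1$. A compact family of smooth potentials satisfying $\lambda_k=0$ and $W<\omega$ can be deformed, through smooth potentials satisfying the same conditions, into a family of positive potentials.
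\end{lemma}

\begin{proof}
Let $w=(u^2+\eta^2b^2)^{1/2}$, where $\eta>0$ is so small that $W(w)<\omega$ on the whole family. The potentials $u^\pm=(w\pm u)/2$ are smooth and positive, and $u=u^+-u^-$. For $t\in[0,1]$, Lemma \ref{basic} gives
\[
\lambda_k(-tu^-)\geq\lambda_k(0)=1,\qquad\lambda_k(u^+-tu^-)\leq\lambda_k(u)=0 .
\]
So there is a unique $s=s(u,t)\in(0,1]$ such that $\lambda_k(su^+-tu^-)=0$. It is continuous in $(u,t)$, and $s(u,1)=1$. Since $|su^+-tu^-|\leq w$, letting $t$ decrease from $1$ to $0$ gives the deformation.
\end{proof}

The next lemma is a Perron--Frobenius property of the first Dirac eigenvalue on $S^2$.

\begin{lemma}\label{perron}
If $u$ is smooth and positive and $\lambda_1(u)=0$, then non-zero solutions of \eqref{dirac} have no zeros, and $N(u)=1$.
\end{lemma}

\begin{proof}
The elliptic operator $L=u^{-1}D$ on $S^2$ is self-adjoint for the norm $\|\chi\|^2=\int u|\chi|^2$. By Lemma \ref{basic}, $N(tu)=0$ for $|t|<1$. Hence $\|L\chi\|\geq\|\chi\|$ for all $\chi\in W^{1,2}$, with equality only if $L^2\chi=\chi$.

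Suppose that a solution $\psi\not\equiv0$ vanishes at a point, which we may take to be $0$. By \eqref{dirac} we have $\psi=cz+O(|z|^2)$, so $\chi=\psi/z$ is a Lipschitz spinor on $S^2$. As $L\chi=\psi/\bar z$, we have $\|L\chi\|=\|\chi\|$. But on $\C\setminus\{0\}$,
\[
L^2\chi=\chi-u^{-1}z^{-2}(\bar\psi_2,-\bar\psi_1),
\]
which is a contradiction. So evaluation at a point is injective on the space of solutions, and $N(u)=1$.
\end{proof}

\section{The space of branched immersions}

\subsection{Removal of branch points}

A zero of $\psi$ imposes four real conditions at one point of a surface, so generic paths should avoid branch points (compare \cite{He}). The necessary transversality comes from Hopf's quadratic differential, used as in \cite{LT}. In this subsection $u\in W^{4,2}(S^2)$.

\begin{lemma}\label{hopf}
Let $\psi\not\equiv0$ and $\chi$ solve \eqref{dirac} on $S^2\setminus\{x_1,\dots,x_l\}$, with $\s{\psi}{\chi}=0$ pointwise. Assume that, in a chart centred at $x_j$,
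\[
|\psi||\nabla\chi|+|\chi||\nabla\psi|=O(|z|^{-m_j}),\qquad\text{where } m_j\in\N\text{ and }\textstyle\sum_j m_j\leq3 .
\]
Then $\chi=\theta\psi$ for a constant $\theta\in\Im\Hq$.
\end{lemma}

\begin{proof}
For any solution, set $\rho=|\psi|^2$ and $Q=\psi_1\partial\psi_2-\psi_2\partial\psi_1$. Then $Q\,dz^2$ is a quadratic differential. Equation \eqref{dirac} gives $\partial\rho=\bar\psi_1\partial\psi_1+\bar\psi_2\partial\psi_2$, and then
\begin{equation}\label{gw}
\db Q=\rho\,\partial u-u\,\partial\rho,\qquad
\rho\,\partial\psi_1=(\partial\rho)\psi_1-Q\bar\psi_2,\qquad
\rho\,\partial\psi_2=(\partial\rho)\psi_2+Q\bar\psi_1 .
\end{equation}
Apply these identities to $\psi+t\chi$ and differentiate at $t=0$. By hypothesis $\dot\rho=0$. So $\dot Q\,dz^2$ is meromorphic on $S^2$, with at most three poles counted with multiplicity. Therefore $\dot Q=0$.

It follows that $\chi$ satisfies the last two equations of \eqref{gw}, with the coefficients $\rho$ and $Q$ of $\psi$. Together with \eqref{dirac}, they form an $\Hq$-linear system which prescribes the full gradient on the connected set $\{\rho>0\}$. Hence $\chi=\theta\psi$ for a constant $\theta\in\Hq$, and $\theta$ is imaginary since $\s{\psi}{\chi}=0$.
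\end{proof}

We apply this lemma to solutions of $(D-u)\chi=\xi\delta_x$, where $\delta_x$ is the Dirac mass. Subtracting the Cauchy kernel and using interior estimates on dyadic annuli, one finds that $|\chi|+|z||\nabla\chi|=O(|z|^{-1})$ near $x$, and that $\chi$ is bounded only if $\xi=0$. So $x$ has $m_j=1$ if $\psi(x)=0$.

Let
\[
\X=\{(u,\psi)\in W^{4,2}\times W^{5,2}:\ \psi\not\equiv0,\ D\psi=u\psi\},
\]
and let $\X^*\subset\X$ be the subset on which $\psi$ has no zeros.

\begin{prop}\label{generic}
The space $\X$ is a Hilbert manifold, and $\X^*$ is dense in it. If $\mathscr O\subset\X$ is open and connected, then $\mathscr O\cap\X^*$ is path connected.
\end{prop}

\begin{proof}
For $\psi\not\equiv0$ and $\theta\in\Im\Hq$, let $F(u,\psi,\theta)=(D-u)\psi-b\,\theta\psi\in W^{4,2}$. Since $\int\s{(D-u)\psi}{\theta\psi}=0$, we have $F^{-1}(0)=\X\times\{0\}$. By ellipticity, the range of $dF$ is closed and of finite codimension. An element $\chi$ of its annihilator satisfies
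\begin{equation}\label{annih}
(D-u)\chi=0,\qquad\s{\psi}{\chi}=0,\qquad\int b\s{\chi}{\theta\psi}=0\quad\text{for all }\theta\in\Im\Hq .
\end{equation}
By Lemma \ref{hopf}, $\chi=0$. So $\X$ is a manifold.

Now suppose that $\psi(x)=0$. We claim that $(\dot u,\dot\psi,\dot\theta)\mapsto(dF(\dot u,\dot\psi,\dot\theta),\dot\psi(x))$ is onto. An element $(\chi,-\xi)$ of the annihilator satisfies \eqref{annih}, with the first equation replaced by $(D-u)\chi=\xi\delta_x$. Lemma \ref{hopf} gives $\chi=\theta\psi$. So $\chi$ is bounded and $\xi=0$, and then $\chi=0$ as before.

Therefore $\{(u,\psi,x):\psi(x)=0\}$ is a $C^1$ submanifold of $\X\times S^2$ of codimension $4$. Its projection to $\X$ is a Fredholm map of index $-2$ with image $\X\setminus\X^*$. By Smale's transversality theorem \cite{S2}, this image is missed by a generic point, and by a generic path with given ends in $\X^*$.
\end{proof}

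\subsection{Connectedness of the immersions of a given level}

For $k\geq0$, let
\[
\PP_k(\omega)=\{u\in L^2(\C):\ \lambda_k(u)\leq0,\ W(u)<\omega\}.
\]

\begin{prop}\label{connected}
The set $\PP_k(\omega)$ is non-empty if and only if $\omega>4\pi k$. In that case it is path connected, and for $k\geq1$ it contains the potential of an immersion of level $k$.
\end{prop}

\begin{rem}
For positive potentials, the first assertion is the sharp bound $\lambda^2\,\mathrm{Area}\geq4\pi k$ for the $k$-th positive Dirac eigenvalue $\lambda$ of a metric on $S^2$. It is due to B\"ar \cite{Ba} for $k=1$ and to Martynyuk \cite{Mt} in general. We recover it along the way; the point here is the connectedness.
\end{rem}

\begin{proof}
The segment from $u\in\PP_k(\omega)$ to $\max\{u,0\}$ stays in $\PP_k(\omega)$. For $k=0$, so does the segment from $\max\{u,0\}$ to $0$, which settles this case. We now argue by induction, with $k\geq1$.

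If $u\in\PP_k(\omega)$ and $\eta>0$ is small, the segment from $u$ to $u+\eta b$ stays in $\PP_k(\omega)$ and ends at an interior point. Consequently, every element of $\PP_k(\omega)$ sufficiently close to $u$ lies in the path component of $u$.

\textbf{Step 1: Reduction to a mean-convex immersion.}
We join $u$ to the potential of a smooth conformal immersion $\vp$ of level $k$, with $H>0$ and $N=1$, whose third coordinate is maximal only at $z=0$.

First join $u$ to $\max\{u,0\}+\eta b$, and then to a nearby smooth positive potential with $\lambda_k<0$. Scale this potential down until $\lambda_k=0$, and call it $u$ again.

Suppose that $N(u)\geq2$. Choose a point where some solution $\chi_1$ does not vanish, and a solution $\chi_2\not\equiv0$ which vanishes there. There is a smooth $v$ with $\int v|\chi_2|^2=0\neq\int v|\chi_1|^2$. Define $c(t)=O(t)$ by $\lambda_k(u+tv-c(t)b)=0$.

If $N$ kept its value along a sequence $t\to0$, the kernels would converge to that of $D-u$. Pairing the two equations and passing to the limit would give $\int(v-c'b)|\chi|^2=0$ for all $\chi\in\ker(D-u)$, where $c'$ is a limit point of $c(t)/t$. This contradicts the choice of $v$. So finitely many small perturbations achieve $N(u)=1$.

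By Proposition \ref{generic}, a further small perturbation gives a $C^4$ immersion. Approximate it in $C^3$ by a smooth immersion with a unique highest point, and reparametrise conformally. These operations change $u/b$ uniformly little, so they preserve $H>0$, $N=1$ and the level. Finally, move the highest point to $z=0$ by a path of M\"obius reparametrisations.

\textbf{Step 2: Splitting off a round sphere.}
Since $H>0$, we have $\n(0)=e_3=(0,0,1)$. For $r>0$, the point $p(r)=\vp(0)+r\rho(0)e_3$ is not on the surface. By Lemma \ref{inversion}, the potentials $u_{p(r)}$ form a path with $N=1$ and constant energy, which tends to $u$ as $r\to\infty$. Hence $\lambda_k(u_{p(r)})=0$ for all $r>0$.

Near $z=0$, uniformly for $r\leq1$,
\[
|\vp-p(r)|^2=\rho(0)^2(|z|^2+r^2)\big(1+O(|z|)\big),\qquad\s{\vp-p(r)}{\n}=-r\rho(0)+O(|z|^2).
\]
Away from $z=0$, the distance $|\vp-p(r)|$ is bounded below. Since $b_r=r/(|z|^2+r^2)$, formula \eqref{up} gives $|u_{p(r)}-b_r|\leq Cb$. By dominated convergence there is $V\in L^2$ such that
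\begin{equation}\label{split}
u_{p(r)}-b_r\to V\quad\text{in }L^2\text{ as }r\to0 .
\end{equation}
Lemma \ref{decouple} yields $W(V)=W(u)-4\pi$ and $\inf_j\max\{\lambda_{k-j}(V),\lambda_j(b)\}=0$. The terms with $j\geq2$ are at least $\lambda_2(b)>0$, and those with $j\leq1$ are at least $\lambda_{k-1}(V)$. Therefore $V\in\PP_{k-1}(\omega-4\pi)$. By induction, $\omega>4\pi k$.

\textbf{Step 3: Conclusion.}
Let $\mathscr K\subset\PP_{k-1}(\omega-4\pi)$ be compact, and let $\eta>0$ be small. For $V\in\mathscr K$, set
\[
G_r(V)=V+\eta b+(1+\eta)b_r .
\]
We have $\lambda_{k-1}(V+\eta b)<0$ and $\lambda_1((1+\eta)b)<0$. By Lemma \ref{decouple}, there is $c>0$ such that $\lambda_k\leq-c$ and $W\leq\omega-c$ on $G_r(\mathscr K)$ for all small $r$. In particular $\PP_k(\omega)\neq\varnothing$ if $\omega>4\pi k$.

Given $u,u'\in\PP_k(\omega)$, let $V,V'$ be the potentials obtained in Step 2. By induction we may take for $\mathscr K$ a path joining them. For $\eta$ small, the segment from $u_{p(r)}$ to $u_{p(r)}+\eta(b+b_r)$ lies in $\PP_k(\omega)$. By \eqref{split}, its end is at distance $o(1)$ from $G_r(V)$ as $r\to0$. So $u$ is joined to $G_r(V)$ for small $r$. Likewise $u'$ is joined to $G_r(V')$, and $G_r(\mathscr K)$ joins these two points.
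\end{proof}

By Lemma \ref{basic}(c), an immersion of level $k$ therefore satisfies
\begin{equation}\label{levelbound}
W(\vp)\geq4\pi\max\{k,1-k\}.
\end{equation}
The cost of passing from level $k-1$ to level $k$ will be
\[
\omega_k=\inf\{W(u):\ u\text{ smooth},\ \lambda_{k-1}(u)=\lambda_k(u)=0\}.
\]

\begin{theorem}\label{criterion}
Let $\vp_0,\vp_1\in\{W<\omega\}$ have levels $k_0\leq k_1$. They can be joined in $\{W<\omega\}$ if and only if $\omega_k<\omega$ for all $k$ with $k_0<k\leq k_1$.
\end{theorem}

\begin{proof}
Let $u_t$ be the potentials along a path from $\vp_0$ to $\vp_1$, and let $k_0<k\leq k_1$. The closed sets $\{t:\lambda_{k-1}(u_t)\geq0\}$ and $\{t:\lambda_k(u_t)\leq0\}$ cover $[0,1]$. They contain $0$ and $1$ respectively, so they meet. This gives the necessity.

For the converse, let $Y_k$ be the set of smooth potentials with $\lambda_k=0$ and $W<\omega$. We claim that $Y_k$ is path connected. By Lemma \ref{basic}(c) we may assume that $k\geq1$, and by Lemma \ref{positive} it suffices to join two positive elements.

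Join them in $\PP_k(\omega)$ by Proposition \ref{connected}. Take the positive part of this path and add $\eta b$. The resulting path has $\lambda_k<0$, so it can be replaced by a nearby polygonal path of smooth positive potentials. Connect its ends to the two given potentials by segments. Now multiply each potential on the path by the unique factor in $(0,1]$ which makes $\lambda_k$ vanish. This proves the claim.

Over a path in $Y_k$, the pairs $(u,\psi)\in\X$ with $\int b|\psi|^2=1$ form a compact set. It projects onto the parameter interval with spheres $S^{4N(u)-1}$ as fibres, so it is connected. Hence all pairs $(u,\psi)\in\X$ with $u\in Y_k$ lie in one component of $\X\cap\{W<\omega\}$. If $\omega_k<\omega$, then $Y_{k-1}$ meets $Y_k$, and this component is the same for $k-1$ and $k$.

We may assume that $\vp_0$ and $\vp_1$ are conformal. By Proposition \ref{generic}, their data are joined in $\X^*\cap\{W<\omega\}$. This gives a path of $C^4$ immersions with $W<\omega$, which we then smooth.
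\end{proof}

\subsection{Potentials with a double kernel}\label{walls}

We first recall the Morin surface. With $P=z^4+2\sqrt3z^2-1$, the map
\[
\vec X=\Re\Big(\frac{i(z^3-z)}{P},\ \frac{z^3+z}{P},\ \frac{i(z^4+1)}{2P}\Big)
\]
is Kusner's minimal sphere with four embedded planar ends \cite{K}. The function $X_2+iX_1=z/P+\overline{z^3/P}$ vanishes only at $0$ and $\infty$, where $\vec X=0$. So $e_3$ is not on this surface. By \cite{Br}, $\vp_M=I_{e_3}\circ\vec X$ extends to a smooth Willmore immersion of $S^2$ of energy $16\pi$.

Let $\sigma(z)=i/\bar z$ and $R(y_1,y_2,y_3)=(-y_2,y_1,y_3)$. Substitution gives $\vec X\circ\sigma=R\circ\vec X$, hence
\begin{equation}\label{symmetry}
\vp_M\circ\sigma=R\circ\vp_M .
\end{equation}
Here $\sigma$ reverses the orientation and $R$ is a rotation. So the set of levels of $\vp_M$ is invariant under $k\mapsto1-k$. It is a non-empty interval of integers, with at most two elements by \eqref{plucker}. Therefore \emph{the levels of $\vp_M$ are exactly $0$ and $1$}.

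\begin{prop}\label{omega}
We have $\omega_k=\omega_{2-k}$, and $16\pi\leq\omega_k\leq\max\{16\pi,4\pi(k+1)\}$ for $k\geq1$.
\end{prop}

\begin{proof}
The symmetry is Lemma \ref{basic}(c), and the lower bound is \eqref{plucker}. The Morin surface gives $\omega_1=16\pi$. For $k\geq2$ we use radial potentials.

\textbf{Step 1: Separation of variables.}
Decompose $\HH$ according to the weights $\pm m$, $m\in\{\frac12,\frac32,\dots\}$, of the rotations $\psi\mapsto e^{i\vartheta/2}\psi(e^{i\vartheta}\,\cdot)$. Let $\HH'$ be the summand $m=\frac12$, and let $\HH''$ be its orthogonal complement. Both are preserved by $J$, by dilations, and by $K_u$ when $u$ is radial. We obtain sequences $\lambda'_i(u)$ and $\lambda''_j(u)$, related to $\lambda_k(u)$ by \eqref{merge}. Lemma \ref{basic}(a),(c) and Lemma \ref{decouple} apply to each of them.

In the variable $x=\log|z|$, equation \eqref{dirac} in weight $m$ becomes the Zakharov--Shabat system
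\[
\dot f_1=mf_1-qf_2,\qquad\dot f_2=-mf_2+qf_1,\qquad q=2|z|u .
\]
For $q=ta\,\mathrm{sech}(ax)$ with $t,a>0$, this system has a decaying solution exactly when $t=m/a+j+\frac12$ for an integer $j\geq0$. That solution is unique up to a factor \cite{SY}.

The case $a=1$ is $u=tb$. The case $a=3$ is $u=tv$, where
\[
v=\frac{3|z|^2}{1+|z|^6},\qquad W(v)=12\pi .
\]
Fix $0<\eta<\frac13$. For $s,t\in[1-\eta,1+\eta]$ we obtain
\begin{align*}
&\lambda_1'(sv)<0<\lambda_2'(sv),&&\lambda_0''(sv)<0<\lambda_2''(sv),&&\operatorname{sign}\lambda_1''(sv)=\operatorname{sign}(1-s),\\
&\lambda_0''(tb)<0<\lambda_1''(tb),&&\lambda_0'(tb)<0<\lambda_2'(tb),&&\operatorname{sign}\lambda_1'(tb)=\operatorname{sign}(1-t).
\end{align*}

\textbf{Step 2: Gluing.}
On the square $(s,t)\in[1-\eta,1+\eta]^2$, consider the smooth potentials
\[
u_{s,t}=sv-tb_r\quad\text{if }k=2,\qquad u_{s,t}=sv+(1+\eta)\sum_{i=1}^{k-3}b_{r_i}+tb_r\quad\text{if }k\geq3 .
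\]
The scales $r_1\gg r_2\gg\dots\gg r$ are chosen small one after the other. By Lemma \ref{decouple}, $\lambda''_1(u_{s,t})$ has opposite signs on the two sides $s=1\pm\eta$. Likewise $\lambda'_{k-1}(u_{s,t})$ has opposite signs on the two sides $t=1\pm\eta$.

By the Poincar\'e--Miranda theorem, both vanish at some point of the square. At that point \eqref{merge} gives $\lambda_{k-1}=\lambda_k=0$. The energy is at most $(1+\eta)^2\max\{16\pi,4\pi(k+1)\}+o(1)$, and we let $\eta\to0$.
\end{proof}

\section{Proof of the main results}

\subsection{Paths and the sphere eversion}

\begin{proof}[Proof of Theorem \ref{main2}]
By \cite{HM}, every immersed Willmore sphere of energy $16\pi$ has Morse index one. So there is a path $\{\vec\Psi_s\}_{s\in[0,s_0]}$ with $\vec\Psi_0=\vp_M$ and $W(\vec\Psi_s)<16\pi$ for $s>0$. The levels of $\vp_M$ are $0$ and $1$. By continuity of $\lambda_{-1}$ and $\lambda_2$, for $s_0$ small the level of $\vec\Psi_{s_0}$ is one of these two integers.

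By \eqref{symmetry}, the path $R^{-1}\circ\vec\Psi_s\circ\sigma$ also starts at $\vp_M$, and it has the same energies. Its end has the other level. By Theorem \ref{criterion}, one of the two ends is joined to $\iota_+$ in $\{W<16\pi\}$, and the other is joined to $\iota_-$. Concatenating the four paths gives an eversion with the required properties.

By Theorem \ref{main3}, which is proved independently below, every class of $\pi_1(\Imm,\iota_+)$ is represented in $\{W<16\pi\}$. Inserting such a loop at the beginning of the eversion gives every homotopy class. Finally, $\iota_+$ and $\iota_-$ have different levels, so no eversion stays below $16\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, parts (2) and (3)]
Let $k_0\leq k_1$ be levels of the two ends. Theorem \ref{criterion} gives
\[
\beta(\A)=\max\big(\{\widehat\beta\}\cup\{\omega_k:\ k_0<k\leq k_1\}\big).
\]
By \eqref{levelbound}, each $k$ in this formula satisfies $\max\{k,2-k\}\leq\lfloor\widehat\beta/4\pi\rfloor$. So Proposition \ref{omega} implies \eqref{formula}.

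Suppose that $\beta(\A)>\widehat\beta$. Then $k_0<k_1$ and $\beta(\A)\geq16\pi$, which is the equality if $\widehat\beta<16\pi$. If $\widehat\beta\geq16\pi$, the equality follows from $\beta(\A)\in4\pi\N$ \cite[Theorem 1.1]{M}.

For (3), let $l$ be the largest integer with $4\pi l<\omega$. By Proposition \ref{connected}, the levels which occur in $\{W<\omega\}$ are $1-l,\dots,l$. If $\omega\leq16\pi$, no $\omega_k$ is less than $\omega$, so there are exactly $2l$ components. If $\omega>16\pi$, then $\omega_k<\omega$ for $3-l\leq k\leq l-1$. All levels except possibly $l$ and $1-l$ then lie in a single component.
\end{proof}

\subsection{A loop around Enneper's surface}

Let $\iota(z)=(x,-y,0)$ be the plane given by $\psi=(1,0)$. Let $\Imm_c$ be the space of immersions $\C\to\R^3$ which are equal to $\iota$ outside the unit disc. By Smale's theorem \cite{S1}, taking the frame of an immersion gives weak homotopy equivalences
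\begin{equation}\label{smale}
\Imm_c\simeq\Omega^2SO(3)\simeq\Omega^2S^3,\qquad\Imm\simeq C^0(S^2,SO(3))\simeq SO(3)\times\Omega^2SO(3).
\end{equation}
For a conformal immersion, the lift of the frame to $S^3$ is given by $\psi/|\psi|$.

\begin{lemma}\label{loop}
For every $\eps>0$, a generator of $\pi_1(\Imm_c,\iota)=\Z$ is represented by a loop along which $W<8\pi+\eps$.
\end{lemma}

\begin{proof}
We may assume that $\eps<8\pi$.

\textbf{Step 1: A plane with one branch point.}
Enneper's surface $\vec Y(z)=(z-\bar z^3/3,\Re z^2)\in\C\times\R$ is minimal, and it passes through the origin only at $z=0$. Moreover $\vec Y(iz)$ is the image of $\vec Y(z)$ under the negative isometry $(w,h)\mapsto(iw,-h)$.

Using radial cut-off functions, replace $\vec Y$ by $(z,0)$ for $|z|\leq\kappa$, and by $(-\bar z^3/3,0)$ for $|z|\geq2/\kappa$. After the two transition annuli are rescaled to unit size, the change is $O(\kappa)$ in $C^2$. For small $\kappa$ we obtain an immersion $\vec Y^\kappa$ of energy $O(\kappa^2)$. It has the same symmetry, and it still meets the origin only at $z=0$.

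The map $\vp_*(z)=I_0(\vec Y^\kappa(1/z))$ is equal to $(3z^3,0)$ near $0$ and to $(-\bar z,0)$ near $\infty$. By the Gauss--Bonnet formula, the total curvature is $-4\pi$ for $\vec Y^\kappa$ and $4\pi$ for $\vp_*$. The form $(H^2-K_g)\,d\mathrm{vol}_g$ is conformally invariant, so $W(\vp_*)=8\pi+O(\kappa^2)<8\pi+\eps$.

Reparametrise $\vp_*$ conformally by a diffeomorphism fixing $0$ and $\infty$, and apply a similarity. We obtain a potential $u_*\in C_c^\infty(\C)$ with $u_*(iz)=-u_*(z)$, and a solution $\psi_*$ on $\C$ which tends to $(1,0)$ at infinity. This solution vanishes only at $0$, where it is holomorphic and has a simple zero. By Lemma \ref{basic}(c),(d), $N(tu_*)$ is even for every $t$. So \eqref{plucker} gives $N(tu_*)=0$ for $t\in[0,1]$.

\textbf{Step 2: Transversality.}
Let $\mathscr U$ be the set of $u\in C_c^\infty(\C)$ with $N(u)=0$ and $W(u)<8\pi+\eps$. For $u\in\mathscr U$, equation \eqref{dirac} has a unique solution $\psi_u\in(1,0)+\HH$. In particular $\psi_{u_*}=\psi_*$. The derivative of $\psi_u$ in a direction $v\in C_c^\infty(\C)$ solves $(D-u)\dot\psi=v\psi_u$.

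We claim that $v\mapsto\dot\psi(x)$ is onto $\C^2$ whenever $\psi_u(x)=0$. Let $\xi$ be orthogonal to its image, and solve $(D-u)\chi=\xi\delta_x$ on $S^2$. Then $\int v\s{\psi_u}{\chi}=0$ for all $v$, so $\s{\psi_u}{\chi}=0$. As a spinor on $S^2$, $\psi_u$ has a simple pole at $\infty$. Lemma \ref{hopf} applies, with exponents $1$ at $x$ and $2$ at $\infty$. So $\chi$ is bounded near $x$, and $\xi=0$.

\textbf{Step 3: The loop.}
By Step 2, there are $v_1,v_2$ such that $(\tau,z)\mapsto\psi_{u_*+\tau_1v_1+\tau_2v_2}(z)$ is a local diffeomorphism at $(0,0)\in\R^2\times\C$. For small $\tau_0$, the origin is its only zero in $\{|\tau|\leq\tau_0\}\times\C$. Hence $\psi/|\psi|$ has degree $\pm1$ as a map $\{|\tau|=\tau_0\}\times S^2\to S^3$.

Join $0$ to $u_*$, and $u_*$ to $u_*+\tau_0v_1$, by segments in $\mathscr U$. Call this path $u_s$. By Step 2 and compactness, there are finitely many $w_j\in C_c^\infty(\C)$ such that $0$ is a regular value of
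\[
(\zeta,s,z)\mapsto\psi_{u_s+\sum_j\zeta_jw_j}(z)
\]
for $\zeta$ small. As $(s,z)$ ranges over three dimensions and the target has four, there are no zeros for almost every small $\zeta$. The spinors at the two ends of $u_s$ have no zeros. So the perturbed path can be reconnected to these ends by short segments without creating any.

Conjugating the circle $|\tau|=\tau_0$ by this path gives a loop of immersions $\vp_s$ of $\C$, normalised by $\vp_s(0)=0$. It is based at $\iota$, it has degree $\pm1$, and $W(\vp_s)<8\pi+\eps$.

\textbf{Step 4: Cutting off.}
Outside a fixed disc the spinors are holomorphic and equal to $(1,0)+O(|z|^{-1})$. Hence $|\nabla^j(\vp_s-\iota)|\leq C|z|^{-j}\log|z|$ for $j\leq2$ and $|z|$ large. Cut off $\vp_s-\iota$ on the annulus $L\leq|z|\leq2L$. For large $L$ this preserves the immersion property and the degree, and it adds at most $CL^{-2}\log^2L$ to the energy. Rescaling by $2L$ gives the required loop in $\Imm_c$.
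\end{proof}

\subsection{Families with $d$ parameters}

\begin{proof}[Proof of Theorem \ref{main}, part (1)]
Fix $\eps>0$, and let $\{\gamma_s\}_{s\in S^1}$ be the loop of Lemma \ref{loop}. Let $\mathscr C$ be the space of finite families of disjoint round discs in the unit disc, each labelled by a point of $S^1$. Discs labelled by the base point are discarded.

The approximation theorem of May and Segal \cite{May,Seg} states that inserting rescaled copies of a generating loop $S^1\to\Omega^2S^3$ in the discs defines a weak homotopy equivalence $\mathscr C\to\Omega^2S^3$. Now replace $\iota$, on each disc with centre $c$, radius $r$ and label $s$, by
\[
\iota(c)+r\gamma_s\big((z-c)/r\big).
\]
This rescaling preserves the energy and the frame of $\gamma_s$. By \eqref{smale}, the resulting map $\mathscr C\to\Imm_c$ is a weak homotopy equivalence.

Flattening a small cap of $\iota_+$ joins it, within $\{W<4\pi+\eps\}$, to an immersion $\vp_\flat$ which contains a flat disc. Implant the above surfaces in this disc and apply a rotation. By \eqref{smale}, we obtain a weak homotopy equivalence $SO(3)\times\mathscr C\to\Imm$.

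Let $\mathscr C_j\subset\mathscr C$ consist of the families of at most $j$ discs. Then $\mathscr C_j$ is obtained from $\mathscr C_{j-1}$ by attaching, along its boundary, a bundle with fibre $[0,1]^j$ over the space of $j$ unlabelled discs. Up to homotopy, this adds only cells of dimension at least $j$. So every map from a $d$-dimensional complex to $\Imm$ is homotopic to one which factors through $SO(3)\times\mathscr C_d$. On the image of this set,
\[
W\leq4\pi+\eps+d(8\pi+\eps).
\]
Letting $\eps\to0$ concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
The preceding argument also applies to maps based at $\vp_\flat$, and $\vp_\flat$ is joined to $\iota_+$ below $4\pi+\eps$. This gives the upper bound.

Suppose now that $\Gamma$ has a based representative with $W<12\pi$. We may assume that it consists of conformal immersions. Since $S^d$ is connected, all of them have level $1$. By Lemma \ref{positive}, their potentials can be deformed to positive ones while keeping $\lambda_1=0$ and $W<12\pi$. During this deformation $N=1$ by \eqref{plucker}, and the solutions have no zeros by \eqref{liyau}.

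Next, deform each positive potential $u$ to $b$ through $c\,((1-t)u+tb)$, where $c=c(u,t)>0$ is determined by $\lambda_1=0$. The energy is no longer controlled, but Lemma \ref{perron} again gives $N=1$ and the absence of zeros.

The kernels therefore form a quaternionic line bundle over the whole homotopy, and the homotopy of potentials lifts to a homotopy of immersions. At the end, all the immersions have potential $b$, so they are images of $\iota_+$ under positive similarities. Thus $\Gamma$ is freely homotopic to a map into $SO(3)\cdot\iota_+$. By \eqref{smale}, $\Imm$ has the weak homotopy type of a topological group, so $\pi_1$ acts trivially on $\pi_d$. Hence $\Gamma$ is rotational, which proves the lower bound.
\end{proof}

\end{document}
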